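\documentclass[11pt,a4paper]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumerate}
\usepackage{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\RR}{\mathbf{R}}
\newcommand{\ZZ}{\mathbf{Z}}
\newcommand{\bd}{\partial}
\newcommand{\CAT}{\mathrm{CAT}}

\title{Gelfand pairs without groups:\\ a characterization of Euclidean buildings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
Let $X$ be a proper geodesically complete $\CAT(0)$ space and $Z \subset X$ be a locally finite, coarsely dense subset. Summation over the spheres of $Z$ defines a family of operators on the functions on $Z$. These operators are known to commute when $X$ is a regular Euclidean building and $Z$ is its set of good vertices, even if $X$ has no automorphism. We prove the converse: if the operators commute, then $X$ is a product of a Euclidean space, of semi-regular trees and of thick locally finite Euclidean buildings. No group action, cell structure or rank condition is assumed. The proof attaches to each point at infinity a type, which it shares with all its antipodes, and uses the types to extend the geodesics of the Tits boundary. Without geodesic completeness, it still shows that the Tits boundary is a spherical building.
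\end{abstract}

\section{Introduction}

A subset $Z$ of a metric space $X$ is called a \textbf{net} if it meets every bounded set in a finite set and if the distance to $Z$ is a bounded function on $X$. For $z \in Z$ and $r \geq 0$, put $S_r(z) = \{z' \in Z \mid d(z,z') = r\}$. We call the net \textbf{commutative} if
\begin{equation}\label{eq:comm}
|S_r(z) \cap S_s(w)| = |S_s(z) \cap S_r(w)| \qquad \text{for all } z, w \in Z \text{ and } r, s \geq 0.
\end{equation}
Equivalently, the operators $A_r$ defined by $A_r f(z) = \sum_{z' \in S_r(z)} f(z')$ commute pairwise.

This condition is what remains of a Gelfand pair once the group is forgotten. Indeed, let a locally compact group $G$ act properly and cocompactly on $X$, and let $K$ be a compact open subgroup fixing a point $x$. The operators $A_r$ of the orbit $Z = Gx$ come from $K$-bi-invariant functions on $G$, so they commute if $(G,K)$ is a Gelfand pair.

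A series of results shows that Gelfand pairs are scarce in non-positive curvature. L\'ecureux~\cite{Lec} and Abramenko--Parkinson--Van Maldeghem~\cite{APVM} excluded them for strongly transitive groups on buildings of non-affine infinite type. Caprace and Ciobotaru~\cite{CC} proved that a cocompact type-preserving group on a thick locally finite Euclidean building forms a Gelfand pair with a special vertex stabilizer only if it is strongly transitive. Monod~\cite{Mo} then showed that every Gelfand pair has a cocompact amenable subgroup. By his work with Caprace~\cite{CM}, it follows that a proper geodesically complete $\CAT(0)$ space with a cocompact Gelfand pair is a product of Euclidean spaces, symmetric spaces, Bruhat--Tits buildings and semi-regular trees.

All these arguments rest on a large group of isometries, whereas commutativity does not. Extending work of Cartwright and M{\l}otkowski~\cite{CaMl}, Parkinson~\cite{Pa} proved that the vertex averaging operators of \emph{every} regular Euclidean building commute. In dimension two there are uncountably many such buildings, and their automorphism group may be trivial (see \cite{Ro} and \cite{BP}). So one may ask which geometry is enforced by commutativity alone. Our main result gives the complete answer for geodesically complete $\CAT(0)$ spaces.

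\begin{theorem}\label{thm:main}
Let $X$ be a proper geodesically complete $\CAT(0)$ space. The following assertions are equivalent.
\begin{enumerate}[(i)]
\item $X$ contains a commutative net.
\item $X$ is isometric to a product $\RR^n \times T_1 \times \dots \times T_p \times \Delta_1 \times \dots \times \Delta_q$ with $n,p,q \geq 0$, where each $T_i$ is a semi-regular tree and each $\Delta_j$ is a thick locally finite irreducible Euclidean building of dimension at least two.
\end{enumerate}
\end{theorem}

Here a \textbf{semi-regular tree} is a locally finite simplicial tree without leaves, whose edges all have the same length, and in which any two vertices at even combinatorial distance have the same degree. The buildings $\Delta_j$ are simplicial and carry their usual metric, up to scale.

The implication from (ii) to (i) is essentially Parkinson's theorem. The content of this paper is the converse, which produces a building out of the counting identity~\eqref{eq:comm}. Its closest group-free predecessor known to us is Ivanov's theorem~\cite{Iv} that infinite locally finite distance-regular graphs are tree-like. That theorem needs no curvature hypothesis, but it belongs to rank one.

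Theorem~\ref{thm:main} also gives new information when there is a group. For instance, it applies to discrete groups, which lie outside the reach of the results on Gelfand pairs quoted above.

\begin{corollary}\label{cor:groups}
Let $G$ be a locally compact group acting continuously, properly and cocompactly by isometries on a proper geodesically complete $\CAT(0)$ space $X$. Let $x \in X$ be a point with open stabilizer. If the compactly supported functions of the form $g \mapsto f(d(x,gx))$ commute under convolution, then $X$ is as in Theorem~\ref{thm:main}(ii).
\end{corollary}

The main step towards Theorem~\ref{thm:main} takes place at infinity, and does not require geodesics to be extendable.

\begin{theorem}\label{thm:boundary}
If an unbounded proper $\CAT(0)$ space contains a commutative net, then its Tits boundary is a spherical building.
\end{theorem}

The proof begins with the observation that, by~\eqref{eq:comm}, the list of increments of a Busemann function $b_\xi$ over a sphere $S_r(z)$ does not depend on $z$. We call this collection of lists the \textbf{type} of $\xi$. Antipodal points have the same type, and the points of a given type form a discrete subset of the Tits boundary. These two properties allow us to prove that Tits geodesics can be extended, and a rigidity theorem of Lytchak~\cite{Ly} then applies. A theorem of Leeb~\cite{Le} brings us back from the boundary to the space.

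Closed sets of boundary points which are stable under taking antipodes were introduced into rank rigidity by Eberlein~\cite{Eb}. They also appear in Stadler's work~\cite{St} on $\CAT(0)$ spaces with a geometric group action. The function $N$ of Section~\ref{sec:N} is a coarse relative of the affine maps studied by Bennett--Mooney--Spatzier~\cite{BMS}.

Types also control the net itself, as the following by-product illustrates.

\begin{proposition}\label{prop:flats}
Let $Z$ be a commutative net in a proper $\CAT(0)$ space and $F$ be a flat meeting $Z$. Then $Z \cap F$ is an orbit of a discrete group of translations of $F$. In particular, the commutative nets of $\RR^n$ are exactly the translates of lattices.
\end{proposition}

Types are constructed in Section~\ref{sec:types}, which also contains the proof of Proposition~\ref{prop:flats}. Theorem~\ref{thm:boundary} is proved in Section~\ref{sec:boundary}. In Section~\ref{sec:buildings} we identify the irreducible factors of $X$ and deduce Theorem~\ref{thm:main} and Corollary~\ref{cor:groups}.

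\section{Types of points at infinity}\label{sec:types}

In this section and the next one, $X$ is an unbounded proper $\CAT(0)$ space and $Z \subset X$ is a commutative net. We fix $D > 0$ such that every point of $X$ is within distance $D$ of $Z$.

\subsection{Busemann functions and angles}

Our reference for $\CAT(0)$ geometry is \cite[Chapters II.8 and II.9]{BH}. The visual boundary $\bd X$ is compact in the cone topology. Endowed with the angular metric $\angle$, which takes values in $[0,\pi]$, it is a complete $\CAT(1)$ space $\bd_T X$, which we call the Tits boundary. Its topology is finer than the cone topology. Two points at angle $\pi$ are called \textbf{antipodal}; they need not be joined by a line in $X$.

For $\xi \in \bd X$, we denote by $b_\xi$ a Busemann function of $\xi$. It is convex, $1$-Lipschitz, and decreases at unit speed along the rays pointing to $\xi$. Only its increments $b_\xi(y) - b_\xi(x)$ matter. They are continuous in $\xi$ for the cone topology, and they are the limits of $d(y,w) - d(x,w)$ as $w \to \xi$. If $c$ and $c'$ are rays issuing from $x$ with endpoints $\eta$ and $\eta'$, then $d(c(t),c'(t))/t$ is non-decreasing in $t$ and
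\begin{equation}\label{eq:slope}
\lim_{t \to \infty} \frac{d(c(t),c'(t))}{t} = 2 \sin \frac{\angle(\eta,\eta')}{2},
\qquad
\lim_{t \to \infty} \frac{b_\xi(c(t)) - b_\xi(x)}{t} = -\cos \angle(\xi,\eta).
\end{equation}
See \cite[II.9.8]{BH} for the first formula and \cite[\S3.1]{KLM} for the second.

The next estimate says that two remote points which are seen under a small angle have almost the same distance increments.

\begin{lemma}\label{lem:smooth}
Let $p, p' \in X$ with $d(p,p') \leq r$. Set $\beta(w) = d(p',w) - d(p,w)$ for $w \in X$, and $\beta(w) = b_w(p') - b_w(p)$ for $w \in \bd X$. Assume either that $w, w' \in X \setminus \{p\}$ and $\theta$ is their comparison angle at $p$, or that $w, w' \in \bd X$ and $\theta = \angle(w,w')$. Then
$$
|\beta(w) - \beta(w')| \leq \frac{r^2}{2t} + t\theta
$$
for every real number $t$ with $0 < t \leq \min\{d(p,w), d(p,w')\}$.
\end{lemma}

\begin{proof}
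Let $c$ and $c'$ be the unit speed geodesics from $p$ to $w$ and to $w'$. Suppose first that $w \in X$, and put $L = d(p,w)$. Since $|\beta(w)| \leq r$, the $\CAT(0)$ inequality gives
$$
\big(t + \beta(c(t))\big)^2 \leq \Big(1 - \frac tL\Big) r^2 + \frac tL \big(L + \beta(w)\big)^2 - t(L-t) \leq t^2 + 2t\beta(w) + r^2.
$$
Together with the triangle inequality, this yields
$$
\beta(w) \leq \beta(c(t)) \leq \beta(w) + \frac{r^2}{2t}.
$$
These inequalities pass to the limit when $w \in \bd X$, and they hold for $w'$ and $c'$ as well. Finally, $|\beta(c(t)) - \beta(c'(t))| \leq d(c(t),c'(t)) \leq t\theta$.
\end{proof}

\subsection{Profiles and types}

Summing \eqref{eq:comm} over $s$, we see that $n_r = |S_r(z)|$ is independent of $z \in Z$. Hence each bounded interval contains only finitely many distances between points of $Z$.

For $z, w \in Z$ and $r \geq 0$, the \textbf{profile} $\Theta_r(z,w) \in \RR^{n_r}$ is the list of the numbers
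$$
d(z',w) - d(z,w), \qquad z' \in S_r(z),
$$
written in non-decreasing order and with multiplicities. For $\xi \in \bd X$, we define $\Theta_r(z,\xi)$ in the same way from the numbers $b_\xi(z') - b_\xi(z)$. Sorting a list is a $1$-Lipschitz operation for the supremum norm. Therefore $\Theta_r(z,\xi)$ is continuous in $\xi$ for the cone topology, and it is the limit of $\Theta_r(z,w)$ as $w \in Z$ tends to $\xi$.

The multiplicity of $s - d(z,w)$ in $\Theta_r(z,w)$ is $|S_r(z) \cap S_s(w)|$. So \eqref{eq:comm} says precisely that
\begin{equation}\label{eq:sym}
\Theta_r(z,w) = \Theta_r(w,z).
\end{equation}
By Lemma~\ref{lem:smooth}, a profile depends very little on its second variable when that variable is far away. The symmetry \eqref{eq:sym} transfers this to the first variable.

\begin{proposition}\label{prop:type}
Let $r \geq 0$ and $\xi, \eta \in \bd X$.
\begin{enumerate}[(i)]
\item The profile $\Theta_r(z,\xi)$ does not depend on $z \in Z$. We denote it by $\Theta_r(\xi)$.
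\item If $\xi$ and $\eta$ are antipodal, then $\Theta_r(\xi) = \Theta_r(\eta)$.
\end{enumerate}
\end{proposition}

\begin{proof}
We use the following consequence of Lemma~\ref{lem:smooth}. Let $p_n, u_n, v_n \in Z$ be such that $d(p_n,u_n)$ and $d(p_n,v_n)$ tend to infinity, while the comparison angle at $p_n$ between $u_n$ and $v_n$ tends to $0$. Then $\Theta_r(p_n,u_n) - \Theta_r(p_n,v_n) \to 0$.

(i) Let $z, z_1 \in Z$ and let $w_n \in Z$ converge to $\xi$. By \eqref{eq:sym} we have
$$
\Theta_r(z,w_n) - \Theta_r(z_1,w_n) = \Theta_r(w_n,z) - \Theta_r(w_n,z_1).
$$
The right-hand side tends to $0$, and the left-hand side tends to $\Theta_r(z,\xi) - \Theta_r(z_1,\xi)$.

(ii) Let $c$ and $c'$ be the rays from a point $z \in Z$ to $\xi$ and to $\eta$. Pick $w_n, w'_n \in Z$ within distance $D$ of $c(n)$ and $c'(n)$ respectively. By \eqref{eq:slope} we have $d(w_n,w'_n)/n \to 2$. Hence the comparison angles at $w_n$ and at $w'_n$ of the triangle $(z,w_n,w'_n)$ tend to $0$. Thus
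\begin{align*}
\Theta_r(z,w_n) = \Theta_r(w_n,z) &= \Theta_r(w_n,w'_n) + o(1)\\
&= \Theta_r(w'_n,w_n) + o(1) = \Theta_r(w'_n,z) + o(1) = \Theta_r(z,w'_n) + o(1),
\end{align*}
and we let $n$ tend to infinity.
\end{proof}

\begin{definition}
The \textbf{type} of $\xi \in \bd X$ is the family $(\Theta_r(\xi))_{r \geq 0}$. The set of all points having the same type as $\xi$ is called the \textbf{type class} of $\xi$.
\end{definition}

A type class is compact in the cone topology, and contains all antipodes of each of its points.

\begin{lemma}\label{lem:ray}
Let $z, z_1 \in Z$ and let $\xi, \xi_1 \in \bd X$ have the same type. If the point at distance $r$ from $z$ on the ray $[z,\xi)$ belongs to $Z$, then so does the point at distance $r$ from $z_1$ on the ray $[z_1,\xi_1)$.
\end{lemma}

\begin{proof}
A point $y \in X$ lies on $[z,\xi)$ if and only if $b_\xi(y) - b_\xi(z) = -d(z,y)$. So the hypothesis and the conclusion both mean that $-r$ is an entry of $\Theta_r(\xi) = \Theta_r(\xi_1)$.
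\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:flats}]
Let $z, z', z_1 \in Z \cap F$ with $z \neq z'$, and let $\xi$ be the endpoint of the ray of $F$ issuing from $z$ and passing through $z'$. Lemma~\ref{lem:ray} with $\xi_1 = \xi$ shows that $z_1 + (z' - z) \in Z \cap F$. Hence $Z \cap F$ is an orbit of a group of translations, which is discrete because $Z$ is locally finite. If $X = F = \RR^n$, this group is cocompact. Conversely, on a lattice the $A_r$ are convolution operators on an abelian group, so they commute.
\end{proof}

\subsection{Discreteness of the type classes}

Call two points of $Z$ \textbf{neighbours} if their distance is at most $3D$. Subdividing geodesics, we see that any two points of $Z$ are joined by a chain of neighbours. Let
$$
\Theta \colon \bd X \to \RR^m, \qquad \xi \mapsto (\Theta_r(\xi))_{r \leq 3D},
$$
where $m = \sum_{r \leq 3D} n_r$ is finite. Each type class lies in a fibre of $\Theta$.

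\begin{lemma}\label{lem:discrete}
Each fibre $E$ of $\Theta$ is totally disconnected in the cone topology. Moreover, there is $\delta > 0$, depending on $E$, such that $\angle(\xi,\eta) \geq \delta$ for all distinct $\xi, \eta \in E$.
\end{lemma}

\begin{proof}
If $z, z'$ are neighbours, then the continuous function $\xi \mapsto b_\xi(z') - b_\xi(z)$ maps $E$ into the finite set of entries of $\Theta(E)$. Choose $\varepsilon > 0$ such that distinct entries differ by at least $\varepsilon$.

These functions separate the points of $E$. Indeed, if they all agree at $\xi$ and $\eta$, then $b_\xi - b_\eta$ is constant on $Z$, hence bounded on $X$, and $\xi = \eta$ by \eqref{eq:slope}. This proves the first assertion. If $\xi \neq \eta$, we also obtain from Lemma~\ref{lem:smooth} that $\varepsilon \leq 9D^2/(2t) + t \angle(\xi,\eta)$ for all $t > 0$. Taking $t = 9D^2/\varepsilon$, we get $\angle(\xi,\eta) \geq \varepsilon^2/(18D^2)$.
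\end{proof}

By the dimension of a $\CAT(1)$ space we mean its geometric dimension. It equals the supremum of the topological dimensions of the compact subsets \cite[Theorem~A]{Kl}.

\begin{corollary}\label{cor:dim}
The Tits boundary $\bd_T X$ is finite-dimensional.
\end{corollary}

\begin{proof}
On a compact subset $C$ of $\bd_T X$, the Tits topology and the cone topology coincide. So $\Theta \colon C \to \RR^m$ is a continuous map with zero-dimensional fibres, and $\dim C \leq m$ by Hurewicz' theorem \cite[Theorem~VI~7]{HW}.
\end{proof}

\section{The spherical building at infinity}\label{sec:boundary}

Geodesics in the Tits boundary of a $\CAT(0)$ space need not be extendable, even if the space is geodesically complete and cocompact. The purpose of this section is to show that a commutative net rules this out. Theorem~\ref{thm:boundary} will follow.

\subsection{Existence of antipodes}

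The following lemma replaces the extension of a ray $[z,\xi)$ to a line.

\begin{lemma}\label{lem:antipode}
For all $\xi \in \bd X$ and $z \in Z$, there is an antipode $\xi'$ of $\xi$ such that
\begin{equation}\label{eq:antipode}
b_{\xi'}(y) - b_{\xi'}(z) \geq b_\xi(z) - b_\xi(y) - 2D \qquad \text{for all } y \in X.
\end{equation}
\end{lemma}

\begin{proof}
Let $c$ be the ray from $z$ to $\xi$. Pick $z_n \in Z$ within distance $D$ of $c(n)$, and put $r_n = d(z,z_n)$. Then $b_\xi(z) - b_\xi(z_n) \geq n - D \geq r_n - 2D$. So the profile $\Theta_{r_n}(z_n,\xi)$ has an entry which is at least $r_n - 2D$. By Proposition~\ref{prop:type}(i), the same holds for $\Theta_{r_n}(z,\xi)$. In other words, there is $y_n \in S_{r_n}(z)$ with $b_\xi(y_n) - b_\xi(z) \geq r_n - 2D$. For every $y \in X$ we then have
$$
d(y,y_n) - d(z,y_n) \geq b_\xi(y_n) - b_\xi(y) - r_n \geq b_\xi(z) - b_\xi(y) - 2D.
$$
Hence any accumulation point $\xi' \in \bd X$ of $(y_n)$ satisfies \eqref{eq:antipode}. Taking $y = c(t)$ in \eqref{eq:antipode} and using \eqref{eq:slope}, we find $-\cos\angle(\xi',\xi) \geq 1$.
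\end{proof}

\subsection{A coarse metric attached to a type}\label{sec:N}

Fix a type class $E$. For $x, y \in X$, set
$$
N(x,y) = \max_{\xi \in E} \big( b_\xi(x) - b_\xi(y) \big).
$$
The function $N$ vanishes on the diagonal, is $1$-Lipschitz in each variable, is convex in the \emph{first} variable, and satisfies $N(x,y) \leq N(x,u) + N(u,y)$. Since $E$ is stable under taking antipodes, Lemma~\ref{lem:antipode} gives $N(y,z) \geq N(z,y) - 2D$ for $y \in X$ and $z \in Z$. Hence
\begin{equation}\label{eq:Nsym}
|N(x,y) - N(y,x)| \leq 4D \qquad \text{for all } x, y \in X.
\end{equation}
For $\eta \in \bd X$, we write $\angle(\eta,E) = \inf_{\xi \in E} \angle(\eta,\xi)$.

\begin{lemma}\label{lem:Nslope}
If $c$ is a ray from $x$ to $\eta$, then $N(x,c(t))/t$ and $N(c(t),x)/t$ both tend to $\cos\angle(\eta,E)$ as $t \to \infty$.
\end{lemma}

\begin{proof}
By \eqref{eq:Nsym} it is enough to treat $N(x,c(t))/t$. By \eqref{eq:slope}, its lower limit is at least $\cos\angle(\eta,\xi)$ for each $\xi \in E$.

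Let $a$ be its upper limit. Choose $t_n \to \infty$ and $\xi_n \in E$ such that the numbers $a_n = \big(b_{\xi_n}(x) - b_{\xi_n}(c(t_n))\big)/t_n$ tend to $a$. We may assume that $\xi_n$ converges to some $\xi \in E$ in the cone topology. By convexity, $b_{\xi_n}(c(s)) - b_{\xi_n}(x) \leq -a_n s$ for $0 \leq s \leq t_n$. In the limit, $b_\xi(c(s)) - b_\xi(x) \leq -as$ for all $s \geq 0$. Thus $a \leq \cos\angle(\eta,\xi) \leq \cos\angle(\eta,E)$ by \eqref{eq:slope}.
\end{proof}

\begin{proposition}\label{prop:key}
Let $\eta, \eta' \in \bd X$ be antipodal. Then
$$
\angle(\eta',\xi) \leq \pi - \angle(\eta,E) \qquad \text{for all } \xi \in E.
$$
\end{proposition}

\begin{proof}
Put $a = \cos\angle(\eta,E)$ and $a' = \cos\angle(\eta',E)$. Let $c$ and $c'$ be the rays from a point $x$ to $\eta$ and to $\eta'$, and let $u_t$ be the midpoint of $[c(t),c'(t)]$. Since $d(c(t),c'(t))/t \to 2$, the $\CAT(0)$ inequality
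$$
d(x,u_t)^2 \leq t^2 - \tfrac14 d(c(t),c'(t))^2
$$
shows that $d(x,u_t) = o(t)$. By convexity of $N(\,\cdot\,, c'(t))$, we have
$$
N(u_t,c'(t)) \leq \tfrac12 N(c(t),c'(t)) \leq \tfrac12 \big( N(c(t),x) + N(x,c'(t)) \big).
$$
Divide by $t$ and apply Lemma~\ref{lem:Nslope}. This gives $a' \leq \frac12(a + a')$, that is, $a' \leq a$. For $\xi \in E$, we conclude from \eqref{eq:slope} and Lemma~\ref{lem:Nslope} that
$$
-\cos\angle(\eta',\xi) = \lim_{t \to \infty} \frac{b_\xi(c'(t)) - b_\xi(x)}{t} \leq \lim_{t \to \infty} \frac{N(c'(t),x)}{t} = a' \leq \cos\angle(\eta,E).
$$
This is the required inequality.
\end{proof}

\subsection{Extending Tits geodesics}

\begin{corollary}\label{cor:extend}
For each $\xi \in \bd X$ there is $\rho \in (0,\pi)$ with the following property. If $0 < \angle(\eta,\xi) < \rho$ and if $\eta'$ is any antipode of $\eta$, then the Tits segments $[\eta,\xi]$ and $[\xi,\eta']$ form a geodesic of length $\pi$.
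\end{corollary}

\begin{proof}
Let $E$ be the type class of $\xi$, let $\delta \leq \pi$ be as in Lemma~\ref{lem:discrete}, and put $\rho = \delta/2$. Then $\xi$ is the point of $E$ nearest to $\eta$. Proposition~\ref{prop:key} gives $\angle(\eta,\xi) + \angle(\xi,\eta') \leq \pi = \angle(\eta,\eta')$. Both summands are smaller than $\pi$, so the two segments exist, and their concatenation is a geodesic.
\end{proof}

We shall use the following rigidity theorem.

\begin{theorem}[Lytchak {\cite[Main Theorem]{Ly}}]\label{thm:Lytchak}
Let $\Sigma$ be a finite-dimensional geodesically complete $\CAT(1)$ space. Assume that $\Sigma$ has a non-empty proper closed subset which contains all antipodes of each of its points. Then $\Sigma$ is a non-trivial spherical join or a spherical building.
\end{theorem}

A spherical join of spherical buildings is a spherical building. So Theorem~\ref{thm:boundary} is contained in the next statement.

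\begin{proposition}\label{prop:join}
The Tits boundary $\bd_T X$ is a spherical join $\Sigma_1 * \dots * \Sigma_k$, where each $\Sigma_i$ is one of the following:
\begin{enumerate}[(a)]
\item a set of at least two pairwise antipodal points;
\item a connected thick irreducible spherical building of dimension at least one.
\end{enumerate}
\end{proposition}

\begin{proof}
A join of $k$ non-empty spaces has dimension at least $k-1$. So by Corollary~\ref{cor:dim}, we can write $\bd_T X$ as a finite join of factors that are not themselves non-trivial joins. Let $\Sigma$ be one of these factors. It is a closed $\pi$-convex subset of $\bd_T X$, hence a complete finite-dimensional $\CAT(1)$ space. It contains all antipodes of its points, and such antipodes exist by Lemma~\ref{lem:antipode}.

Assume that (a) fails. Then $\Sigma$ contains a non-constant geodesic. By Lemma~\ref{lem:discrete}, the points of $\Sigma$ do not all have the same type. It follows that $\Sigma$ is connected: otherwise any two of its points would be antipodal or have a common antipode, and would have the same type by Proposition~\ref{prop:type}(ii). It also follows that the points of $\Sigma$ of a given type form a subset as in Theorem~\ref{thm:Lytchak}.

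Consider a non-constant geodesic of $\Sigma$ ending at $\xi$. Choose $\eta \neq \xi$ on it, close to $\xi$, and an antipode $\eta'$ of $\eta$. By Corollary~\ref{cor:extend}, the segment $[\xi,\eta'] \subset \Sigma$ extends our geodesic beyond $\xi$ as a local geodesic. As $\Sigma$ is complete, it is therefore geodesically complete.

By Theorem~\ref{thm:Lytchak}, the space $\Sigma$ is a spherical building. Every spherical building is isometric to a join of a (possibly empty) sphere and of thick irreducible buildings \cite[\S3.3 and \S3.7]{KL}. Since $\Sigma$ has positive dimension and is not a join, (b) holds.
\end{proof}

\section{Euclidean buildings and commutative nets}\label{sec:buildings}

We keep the hypotheses of Section~\ref{sec:types}, and assume in addition that $X$ is geodesically complete. A join decomposition of $\bd_T X$ is then induced by a product decomposition of $X$, see \cite[II.9.24]{BH}. Proposition~\ref{prop:join} thus yields
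\begin{equation}\label{eq:product}
X = X_1 \times \dots \times X_k \qquad \text{with } \bd_T X_i = \Sigma_i.
\end{equation}
Each $X_i$ is proper and geodesically complete. The net $Z$ need not be a product, so we shall study each factor inside $X$. Note that the Busemann function of a point of $\bd X_i$ depends only on the $X_i$-coordinate.

\subsection{Factors of higher rank}

\begin{theorem}[Leeb {\cite[Main Theorem]{Le}}]\label{thm:Leeb}
Let $Y$ be a proper geodesically complete $\CAT(0)$ space whose Tits boundary is a connected thick irreducible spherical building. Then $Y$ is a Riemannian symmetric space or a Euclidean building.
\end{theorem}

In this statement, Euclidean buildings are meant in the metric sense of \cite{KL}, and need not be simplicial. When the boundary is thick and irreducible, there are three possibilities. They correspond to the translation subgroup of the group generated by the reflections in the branching walls of an apartment (see \cite[\S4.9]{KL} and \cite[\S4]{KW}).
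\begin{enumerate}[(I)]
\item That subgroup is trivial, and $Y$ is the Euclidean cone over its boundary.
\item It is a lattice, and $Y$ is a thick simplicial Euclidean building.
\item It is dense, and the branching walls of some parallel class are dense in an apartment.
\end{enumerate}

\begin{lemma}\label{lem:higher}
If $\Sigma_i$ is as in Proposition~\ref{prop:join}(b), then $X_i$ is a thick locally finite irreducible simplicial Euclidean building of dimension at least two.
\end{lemma}

\begin{proof}
Since $\Sigma_i$ is connected and is not a join, $X_i$ has no direct factor $\RR$. By \cite[II.2.14]{BH}, this means that $X_i$ is not a union of pairwise parallel lines. Fix $\xi \in \bd X_i$. We go through the cases left open by Theorem~\ref{thm:Leeb}.

Suppose that $X_i$ is a symmetric space. Each $x \in X_i$ lies on a unique line with endpoint $\xi$, and the other endpoint of that line depends continuously on $x$. It belongs to the type class of $\xi$, which is totally disconnected by Lemma~\ref{lem:discrete}. So it does not depend on $x$, and $X_i$ is a union of parallel lines. This is a contradiction.

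Suppose that $X_i$ is a cone as in (I). Let $Q$ be a Weyl sector based at its tip. As $Z$ is a net, there is $z \in Z$ whose $X_i$-coordinate $x$ is such that $Q$ contains the closed ball of radius $3D$ around $x$ in $X_i$. Extend $[x,\xi)$ to a line, with other endpoint $\xi'$, and put $f = b_\xi + b_{\xi'}$. This convex function on $X$ attains its minimum at $z$. Every Busemann function of $X_i$ is affine on $Q$, because $Q$ lies in an apartment whose boundary contains any prescribed point of $\bd X_i$. Hence $f$ is constant on the set of neighbours of $z$. By Proposition~\ref{prop:type}(i), the sum
$$
\sum_{z' \text{ neighbour of } z_1} \big( f(z') - f(z_1) \big)
$$
does not depend on $z_1 \in Z$, so it always vanishes. Therefore, if $f$ is minimal at $z_1$, it is minimal at all neighbours of $z_1$. It follows that $f$ is constant on $Z$, hence bounded on $X$. Being convex, it is constant along every line, hence constant. So at each point of $X_i$, the rays pointing to $\xi$ and to $\xi'$ form a line. This is the same contradiction as before.

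In case (III), the wall tree of the parallel class in question has infinitely many branch points in a compact interval, each of which emits a ray leaving the line through that interval. This tree is not proper. As it embeds isometrically in $X_i$, this case is impossible too.

We are left with case (II). The building is locally finite because $X_i$ is proper.
\end{proof}

\subsection{Factors of rank one}

If $\Sigma_i$ consists of two points, then only two rays issue from each point of $X_i$, and $X_i = \RR$. For the rest of this subsection we assume that $\Sigma_i$ consists of at least three pairwise antipodal points. We write $T = X_i$ and $X = T \times Y$, where $Y$ may be a point. Let $V \subset T$ be the projection of $Z$.

\begin{lemma}\label{lem:spheres}
Let $(x,y)$ and $(x',y')$ be points of $Z$ with $R = d(x,x') > 0$.
\begin{enumerate}[(i)]
\item If $x'' \in T$ and $d(x,x'') = R$, then $(x'',y') \in Z$.
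\item If $x_1 \in V$, then every point of $T$ at distance $R$ from $x_1$ lies in $V$.
\item If $(x_1,y_1) \in Z$ and $x'' \in T$ satisfies $d(x_1,x'') = 2R$, then $(x'',y_1) \in Z$.
\end{enumerate}
\end{lemma}

\begin{proof}
Extend the segment from $(x,y)$ to $(x',y')$ to a ray. In the join $\bd_T X = \bd_T T * \bd_T Y$, its endpoint has the form $(\theta,\xi,\eta)$ with $\theta \in [0,\pi/2)$, $\xi \in \bd T$ and $\eta \in \bd Y$. The entry $\eta$ is to be omitted if $\theta = 0$.

Let $\xi_1 \in \bd T$ be arbitrary. Choose $\xi_2 \in \bd T$ distinct from $\xi$ and $\xi_1$, and an antipode $\eta'$ of $\eta$. Then $(\theta,\xi_2,\eta')$ is antipodal both to $(\theta,\xi,\eta)$ and to $(\theta,\xi_1,\eta)$. So these two points have the same type. Every segment of $T$ extends to a ray, so (i) and (ii) follow from Lemma~\ref{lem:ray}.

By (i), the net $Z$ contains two points with the same $Y$-coordinate $y'$ and at distance $2R$ from each other. The segment joining them extends to a ray with endpoint in $\bd T$. All points of $\bd T$ have the same type, so (iii) follows from Lemma~\ref{lem:ray} as well.
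\end{proof}

\begin{lemma}\label{lem:tree}
After rescaling the metric of $X$, the space $T$ is a locally finite simplicial tree with edges of length $1$, and $V$ is one of the two classes of its bipartition. Vertices of degree two are allowed.
\end{lemma}

\begin{proof}
Fix $x \in V$. By Lemma~\ref{lem:spheres}(i) and the local finiteness of $Z$, there are arbitrarily large $R$ for which the sphere of radius $R$ around $x$ in $T$ is finite. By geodesic completeness, the corresponding ball is a union of finitely many segments issuing from $x$. Any two of them meet in a common initial segment. So $T$ is a locally finite metric tree.

Let $\Lambda = \{\pm d(x_1,x_2) \mid x_1, x_2 \in V\}$. Identify a line through $x$ with $\RR$, with origin at $x$. By Lemma~\ref{lem:spheres}(ii), its intersection with $V$ equals $\Lambda$ and is invariant under translation by the elements of $\Lambda$. So $\Lambda$ is a non-trivial subgroup of $\RR$. It is discrete by Lemma~\ref{lem:spheres}(iii), and we rescale so that $\Lambda = 2\ZZ$. Then $V$ is the set of all points at even integral distance from $x$.

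Let $v$ be a branch point of $T$, at distance $a$ from $x$, and let $R > a$ be an even integer. There are two points at distance $R$ from $x$ whose geodesics to $x$ meet for the first time at $v$. They lie in $V$, and their distance is $2(R-a)$. Hence $a$ is an integer. So we may take as vertices the points at integral distance from $x$.
\end{proof}

\begin{lemma}\label{lem:semiregular}
The tree $T$ is semi-regular.
\end{lemma}

\begin{proof}
We use the simplicial structure of Lemma~\ref{lem:tree}. Call a vertex \emph{even} if it lies in $V$ and \emph{odd} otherwise, and write $q(v) + 1$ for the degree of $v$.

Fix $z = (x,y) \in Z$ and a positive multiple $R$ of $4$. By Lemma~\ref{lem:spheres}(i), the number of points of $S_R(z)$ projecting to a given point $x' \in T$ depends only on $j = d(x,x')$. We denote it by $c_j$. It vanishes unless $j$ is an even integer with $j \leq R$, and $c_R = 1$ by Lemma~\ref{lem:spheres}(iii).

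Let $\xi \in \bd T$, and let $x = v_0, v_1, v_2, \dots$ be the vertices of the ray $[x,\xi)$. If $d(x,x') = j$ and $[x,x'] \cap [x,\xi) = [x,v_l]$, then $b_\xi(x') - b_\xi(x) = j - 2l$. On $S_R(z)$, the value $2 - R$ can only arise from $(j,l) = (R-2,R-2)$ or $(R,R-1)$. So its multiplicity in $\Theta_R(\xi)$ is
$$
c_{R-2} + q(v_{R-1}) - 1.
$$
This number is independent of $\xi \in \bd T$. Hence $q$ is constant on the sphere of radius $R-1$ around $x$. Taking $R = 4$ and $R = 8$, and letting $z$ vary, we see that odd vertices at distance $6$ or $14$ from each other have the same degree. Any two vertices lie on a common line, and $\gcd(6,14) = 2$. So $q$ takes a constant value $q_1 \geq 1$ on the odd vertices.

Now take $R = 4$. The value $0$ can only arise from $(j,l) = (0,0)$, $(2,1)$ or $(4,2)$. Its multiplicity in $\Theta_4(\xi)$ is
$$
c_0 + c_2(q_1 - 1) + (q(v_2) - 1)\, q_1.
$$
Hence $q$ is constant on the sphere of radius $2$ around each even vertex.

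If $q_1 \geq 2$, two even vertices at distance $2$ both lie at distance $2$ from a third one. Then $q$ is constant on $V$, and $T$ is semi-regular. If $q_1 = 1$, we erase the odd vertices. This leaves a tree with edges of length $2$ in which the vertices adjacent to any given vertex all have the same degree. That tree is semi-regular.
\end{proof}

\subsection{Characterizing Euclidean buildings}

\begin{proof}[End of proof of Theorem~\ref{thm:main}]
(i) $\Rightarrow$ (ii). If $X$ is bounded, it is a point. Otherwise, consider the decomposition \eqref{eq:product}. By Lemmas~\ref{lem:higher} and~\ref{lem:semiregular}, each factor is a line, a semi-regular tree, or a building of the required kind.

\medskip\noindent
(ii) $\Rightarrow$ (i). The product of two commutative nets $Z'$ and $Z''$ is a commutative net, since its operators are the finite sums $A_r = \sum_{s^2 + t^2 = r^2} A'_s \otimes A''_t$. So it is enough to treat each factor. In $\RR^n$ we take $\ZZ^n$.

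In a semi-regular tree, we take one class of the bipartition. Any two of its vertices are exchanged by an automorphism preserving that class, and this implies \eqref{eq:comm}.

Finally, let $\Delta$ be a thick locally finite irreducible Euclidean building of dimension at least two. Parkinson~\cite{Pa} proves that $\Delta$ is regular. He also proves that, on the set $Z$ of its good vertices, the operators of summation over the vertices at a given vector distance $\lambda$ commute pairwise, where $\lambda$ runs over the dominant coweights. The set $Z$ contains all special vertices of some type, so it is a net. Each $A_r$ is the sum of the finitely many operators for which $\lambda$ has length $r$. Hence $Z$ is commutative.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:groups}]
The stabilizer $G_x$ is compact and open, and $Z = Gx$ is a net. Let $\chi_r$ be the indicator function of $\{g \in G \mid d(x,gx) = r\}$. For a left Haar measure $\mu$ we have
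$$
(\chi_r * \chi_s)(g) = \int_G \chi_r(h)\, \chi_s(h^{-1}g) \, d\mu(h) = \mu(G_x)\, |S_r(x) \cap S_s(gx)|.
$$
Since $G$ is transitive on $Z$, the relations $\chi_r * \chi_s = \chi_s * \chi_r$ amount to \eqref{eq:comm}. Now apply Theorem~\ref{thm:main}.
\end{proof}

\begin{remark}
Two limits of the method should be pointed out. First, the finiteness of the spheres $S_r(z)$ is essential in Lemma~\ref{lem:discrete}. The spherical means of a symmetric space of non-compact type commute for the Riemannian measure, although by Theorem~\ref{thm:main} no net in such a space is commutative. We do not classify the $\CAT(0)$ spaces that are commutative for a non-atomic measure. Second, non-positive curvature is used throughout. We have not decided whether every commutative association scheme with finite valencies, which is connected under finitely many of its relations, is quasi-isometric to a Euclidean building.
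\end{remark}

\end{document}
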